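# A 2-cluster tilting subcategory without an additive generator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iyama asked in 2008 whether every $d$-cluster tilting subcategory ($d\ge 2$) of the module category of a finite-dimensional algebra has an additive generator. We show that the answer is no. Over any algebraic extension of $\mathbb Q$ or $\mathbb F_p$, an explicit self-injective algebra has 2-cluster tilting subcategories, and each of them has infinitely many indecomposable objects. The phenomenon is arithmetic: over $\mathbb C$, the same algebra has no 2-cluster tilting subcategory.

## 1. Introduction

Let $\Lambda$ be a finite-dimensional algebra over a field $k$. A functorially finite subcategory $\mathcal M\subseteq\operatorname{mod}\Lambda$ is *$d$-cluster tilting* if
$$\mathcal M=\{X\mid \operatorname{Ext}^i(\mathcal M,X)=0,\ 0<i<d\}=\{X\mid \operatorname{Ext}^i(X,\mathcal M)=0,\ 0<i<d\}.$$
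Iyama's higher Auslander correspondence [I1] describes such subcategories when they have an additive generator. Iyama and Jasso [IJ] removed that hypothesis by passing to dualizing varieties. For finite-dimensional algebras and $d\geq 2$, it has been unknown whether the hypothesis can fail.

**Question** (Iyama [I2, §2.5]). Does every $d$-cluster tilting subcategory of $\operatorname{mod}\Lambda$ with $d\ge2$ have an additive generator?

The best previous results give equivalent conditions. Ebrahimi and Nasr-Isfahani [EN1, Theorem 4.12] proved that $\mathcal M$ has an additive generator if and only if it is pure semisimple. This is also equivalent to $\operatorname{Ext}^1(\varinjlim\mathcal M,\varinjlim\mathcal M)=0$, by [EN2] for $d=2$ and by Fazelpour and Nasr-Isfahani [FN, Theorem B] in general. As recorded in [FN], all known examples had an additive generator.

We answer the question negatively. Let $C$ be the canonical algebra of type $(3,3,3)$. Its quiver consists of three arms of length three with a common source and a common sink, and its one relation says that the sum of the arms is zero. Put $A=C^{\otimes16}$ and $D=\operatorname{Hom}_k(-,k)$. Let $\Lambda_k$ be the 42-fold trivial extension of $A$. This is the finite-dimensional self-injective algebra whose modules are the $\mathbb Z/42$-graded modules over $A\ltimes DA$, with $DA$ in degree one.

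**Theorem.**

1. *For every field $k$, there are infinitely many non-isomorphic indecomposable $\Lambda_k$-modules $X_n$ with $\operatorname{Ext}^1(X_n,X_{n'})=0$ for all $n,n'$. No 2-cluster tilting subcategory of $\operatorname{mod}\Lambda_k$ has an additive generator.*
2. *If $k$ is algebraic over its prime field, then $\operatorname{mod}\Lambda_k$ has a 2-cluster tilting subcategory.*
3. *If $k$ has characteristic zero and transcendence degree at least two over $\mathbb Q$, then $\operatorname{mod}\Lambda_k$ has no 2-cluster tilting subcategory.*

Parts (1) and (2) give counterexamples over all finite fields and number fields, and over an algebraically closed field of each characteristic. Part (1) also answers the question in [I2, §2.5] of whether an infinite $\operatorname{Ext}^1$-orthogonal family of indecomposables exists. Combining the theorem with [IJ], [EN1] and [FN] gives the following.

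**Corollary.** *Let $\mathcal M$ be a subcategory as in part (2).*

- *It is functorially finite and extension-closed, and has infinitely many indecomposable Ext-projective objects.*
- *It is a 2-abelian, 2-Auslander dualizing $k$-variety with a projective generator and infinitely many indecomposable objects.*
- *The category $\varinjlim\mathcal M$ is neither pure semisimple nor rigid. In particular, [EN2, Question 3.5] has a negative answer.*

We do not settle the cases $d\ge3$, or whether some other algebra gives a counterexample over $\mathbb C$.

**Outline.** Section 2 reduces the existence of a 2-cluster tilting subcategory to showing that rigid objects detect enough self-extensions. Section 3 attaches to each $\Lambda_k$-module cohomology sheaves on a product of weighted projective lines. Section 4 contains the arithmetic step: over a prime field, every coherent sheaf on this product is a summand of the top cohomology of a rigid three-term complex. Section 5 uses these complexes to detect self-extensions, and Section 6 finishes the proof.

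## 2. An existence criterion

In this section $\mathcal C$ is a Hom-finite Krull–Schmidt $k$-linear triangulated category with a Serre functor $\mathbb S$. Put $\sigma=\mathbb S[-2]$, so that
$$\operatorname{Hom}(X,Y[1])\cong D\operatorname{Hom}(Y,\sigma X[1]).\tag{2.1}$$
Write $e(Y)=\dim\operatorname{Hom}(Y,Y[1])$. We call $Y$

- *rigid* if $e(Y)=0$;
- *invariant* if $\sigma Y\cong Y$;
- *detected* if there are an invariant rigid object $R$ and maps $r\colon R\to Y$ and $\xi\colon Y\to Y[1]$ with $\xi r\ne0$.

By (2.1), the vanishing of $\operatorname{Hom}(X,Y[1])$ is symmetric in invariant objects $X,Y$. The approximation arguments below are of the kind used in [IY, BIRS, ZZ].

Let $N$ be invariant and rigid, and let $Y$ be invariant. Complete a minimal right $\operatorname{add}N$-approximation $a$ to a triangle
$$N_0\xrightarrow{a}Y\xrightarrow{b}Y_N\to N_0[1].\tag{2.2}$$
Inside $\operatorname{Hom}(Y,Y[1])$, let $K_N$ consist of the maps that vanish on all maps $N\to Y$. Let $I_N$ consist of those that factor through $\operatorname{add}N[1]$, or equivalently through $a[1]$. Rigidity of $N$ gives $I_N\subseteq K_N$.

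**Lemma 2.1.** *The object $Y_N$ is invariant and $\operatorname{Hom}(N,Y_N)=0$. For each $\xi\in K_N$ there is a unique $\bar\xi\colon Y_N\to Y_N[1]$ with $\bar\xi b=b[1]\xi$. This induces an isomorphism $K_N/I_N\cong\operatorname{Hom}(Y_N,Y_N[1])$.*

*Proof.* Invariance follows from uniqueness of minimal approximations. Applying $\operatorname{Hom}(N,-)$ to (2.2) gives $\operatorname{Hom}(N,Y_N)=0$. By Serre duality, $\operatorname{Hom}(Y_N,N[2])=0$.

If $\xi\in K_N$, write $\xi=\xi'b$ and put $\bar\xi=b[1]\xi'$. It is unique because $\operatorname{Hom}(N_0[1],Y_N[1])=0$. It vanishes exactly when $b[1]\xi=0$, that is, when $\xi\in I_N$. Finally, every map $Y_N\to Y_N[1]$ has the form $b[1]\xi'$, because $\operatorname{Hom}(Y_N,N_0[2])=0$. ∎

**Lemma 2.2.**

(a) *If $Y_N$ is detected, then so is $Y$. Moreover, there is an invariant object $R'$ such that $N\oplus R'$ is rigid and $e(Y_{N\oplus R'})<e(Y_N)$.*

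(b) *If $Y$ is not detected, then $e(Y_N)=e(Y)$.*

*Proof.* (a) By Lemma 2.1 there are an invariant rigid $R$, a map $r\colon R\to Y_N$ and $\xi\in K_N$ with $\bar\xi r\neq0$. Complete a minimal left $\operatorname{add}N[1]$-approximation of $R$ to a triangle
$$N^0\to R'\xrightarrow{c}R\to N^0[1].$$
Then $R'$ is invariant and $\operatorname{Hom}(R',N[1])=0$. Hence also $\operatorname{Hom}(N,R'[1])=0$. It follows that in
$$\operatorname{Hom}(R,R'[1])\to\operatorname{Hom}(R',R'[1])\to\operatorname{Hom}(R',R[1])$$
the first map is surjective and the second is injective. Their composite factors through $\operatorname{Hom}(R,R[1])=0$. Thus $N\oplus R'$ is rigid.

We have $\bar\xi rc\ne0$, since $\operatorname{Hom}(N^0[1],Y_N[1])=0$. We can write $rc=br'$ with $r'\colon R'\to Y$, since $\operatorname{Hom}(R',N_0[1])=0$. Then $b[1]\xi r'=\bar\xi rc\ne0$. So $Y$ is detected and $K_{N\oplus R'}\subsetneq K_N$. As $I_{N\oplus R'}\supseteq I_N$, Lemma 2.1 gives the inequality.

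(b) By assumption $K_N=\operatorname{Hom}(Y,Y[1])$. Suppose that $\xi=a[1]\eta$ is a nonzero element of $I_N$. Since $\mathbb SY\cong Y[2]$, Serre duality gives $\zeta\colon Y\to Y[1]$ with $\zeta[1]\xi\ne0$. Then $\zeta a\ne0$, a contradiction. So $I_N=0$. ∎

Consider the following condition on a subcategory $\mathcal M=\operatorname{add}\mathcal M$ of $\mathcal C$:

$(*)$ $\operatorname{Hom}(\mathcal M,\mathcal M[1])=0$, and every object of $\mathcal C$ is a summand of the cone of a map in $\mathcal M$.

**Lemma 2.3.** *If $(*)$ holds, then $\mathcal M$ is 2-cluster tilting in $\mathcal C$.*

*Proof.* Let $Y$ be a summand of $Z$, with a triangle $M_1\to M_0\to Z\to M_1[1]$ and $M_i\in\mathcal M$. Then $M_0\to Z\to Y$ is a right $\mathcal M$-approximation. If $\operatorname{Hom}(Y,\mathcal M[1])=0$, the inclusion $Y\to Z$ lifts to $M_0$, so $Y\in\mathcal M$.

Now let $Y[1]$ be a summand of such a $Z$. Then $Y\to Z[-1]\to M_1$ is a left $\mathcal M$-approximation. If $\operatorname{Hom}(\mathcal M,Y[1])=0$, the projection $Z[-1]\to Y$ extends to $M_1$, so $Y\in\mathcal M$. ∎

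**Proposition 2.4.** *Suppose that $\mathcal C$ has countably many isomorphism classes, that every object is a summand of an invariant object, and that every invariant non-rigid object is detected. Then some subcategory satisfies $(*)$.*

*Proof.* Let $N$ be invariant and rigid, and let $Y$ be invariant. Among invariant rigid objects $N'$ having $N$ as a summand, choose one minimizing $e(Y_{N'})$. By Lemma 2.2(a), $Y_{N'}$ is not detected, so it is rigid. Since $\operatorname{Hom}(N',Y_{N'})=0$, the invariant object $N''=N'\oplus Y_{N'}[-1]$ is rigid. By (2.2), $Y$ is the cone of a map in $\operatorname{add}N''$.

Enumerate the invariant objects and apply this construction to each in turn, starting from $N=0$. The union of the resulting increasing chain of rigid subcategories satisfies $(*)$. ∎

## 3. The stable category of $\Lambda_k$

In this section $k$ is any field.

### Sheaves

We use standard facts on weighted projective lines [GL]; see [HIMO] for arbitrary fields. Let $X$ be the weighted projective line of type $(3,3,3)$. Its coordinate ring $S_X=k[x_1,x_2,x_3]/(x_1^3+x_2^3+x_3^3)$ is graded by
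$$\mathbb L_X=\langle\vec x_1,\vec x_2,\vec x_3\mid 3\vec x_1=3\vec x_2=3\vec x_3=:\vec c\,\rangle .$$
The dualizing element $\vec c-\vec x_1-\vec x_2-\vec x_3$ has order three. The bundle $T_X=\bigoplus_{0\le\vec a\le\vec c}\mathcal O(\vec a)$ is tilting, with endomorphism algebra $C$.

Let $\mathbb X=X^{16}$ be the product stack, and put $S=S_X^{\otimes16}$ and $\mathbb L=\mathbb L_X^{16}$. Concretely, $\operatorname{coh}\mathbb X$ is the category of finitely generated $\mathbb L$-graded $S$-modules, modulo those killed by a power of the product of the sixteen irrelevant ideals. For $x\in\mathbb L$, we write $x\gg0$ when all sixteen components have sufficiently large degree. Put $\mathcal D=D^b(\operatorname{coh}\mathbb X)$. The following facts come from the Künneth formula and from Serre vanishing on the coarse space $(\mathbb P^1)^{16}$.

- We have $\operatorname{Hom}(\mathcal O(x),\mathcal O(y))=S_{y-x}$. For a coherent sheaf $F$, we have $H^{>0}(\mathbb X,F(x))=0$ when $x\gg0$.
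- The bundle $T=T_X^{\boxtimes16}$ is tilting, with endomorphism algebra $A$. Thus $\mathcal D\simeq D^b(\operatorname{mod}A)$.
- The Serre functor of $\mathcal D$ is $(\omega)[16]$, where $3\omega=0$.

Every twist $U=T(-x)$ is again tilting. Call a sheaf $F$ *$U$-regular* if $\operatorname{Ext}^{>0}(U,F)=0$. On $U$-regular sheaves, $\operatorname{Hom}(U,-)$ is an exact fully faithful functor to $\operatorname{mod}A$. For such an $F$, a projective resolution of $\operatorname{Hom}(U,F)$ gives a resolution of $F$ by $\operatorname{add}U$. In particular $U$ generates $F$. Since $A$ has finite global dimension and $\operatorname{Ext}^{>16}(F,U)=0$, we also have
$$\operatorname{proj.dim}_A\operatorname{Hom}(U,F)\le16.\tag{3.1}$$

### The covering functor

From now on $\mathcal C=\underline{\operatorname{mod}}\,\Lambda_k$. Happel's equivalence [Ha] identifies $D^b(\operatorname{mod}A)$ with $\underline{\operatorname{mod}}^{\mathbb Z}(A\ltimes DA)$. It sends an $A$-module to the same module placed in degree zero. The grading shift $\langle1\rangle$ corresponds to $\mathbb S[1]=(\omega)[17]$; see also [CDIM, §2]. Reducing degrees modulo 42 gives a triangle functor
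$$\pi\colon\mathcal D\to\mathcal C.$$
In both stable categories $\sigma=\Omega^3\langle1\rangle$, so $\pi\sigma\cong\sigma\pi$. On $\mathcal D$ we have
$$\sigma=(\omega)[14],\qquad\langle42\rangle\cong[714]\cong\sigma^{51}.$$
Consequently $\pi\circ[714]\cong\pi$, and
$$\operatorname{Hom}_{\mathcal C}(\pi F,\pi F')=\bigoplus_{n\in\mathbb Z}\operatorname{Hom}_{\mathcal D}(F,F'[714n]).\tag{3.2}$$
The simple modules lie in the image of $\pi$. Hence $\pi U$ generates $\mathcal C$ as a thick subcategory, for every twist $U$ of $T$. We do not assume that $\pi$ is dense.

We use the following case of a theorem of Chan, Darpö, Iyama and Marczinzik [CDIM, Theorem 1.3]: if $A/\operatorname{rad}A$ is separable and $A$ is fractionally Calabi–Yau of finite global dimension, then every $r$-fold trivial extension of $A$ is periodic. Our $A$ satisfies $\mathbb S^3\cong[48]$, so $\Omega$ has finite order on $\mathcal C$. So does $\sigma$. Taking orbit sums, we obtain:
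$$\text{every object of }\mathcal C\text{ is a summand of an invariant object.}\tag{3.3}$$

**Lemma 3.1.** *Let $R$ be a complex of sheaves in degrees $-2,-1,0$ with $\operatorname{Hom}_{\mathcal D}(R,R[1])=0$. Then $\bigoplus_{j=0}^{50}\sigma^j\pi R$ is invariant and rigid.*

*Proof.* Invariance follows from $\sigma^{51}\pi\cong\pi$. By (3.2), it remains to show that $\operatorname{Hom}_{\mathcal D}(R,\sigma^jR[1])=0$ for all $j\in\mathbb Z$. For $j=0$ this is assumed. For $j<0$, the complex $\sigma^jR[1]=R(j\omega)[14j+1]$ lies in positive degrees, so the group vanishes. The duality (2.1) exchanges $j$ and $1-j$, which covers $j>0$. ∎

A *split bundle* will mean a finite direct sum of line bundles $\mathcal O(-x)$.

**Lemma 3.2.** *There are a cohomological functor $\mathcal H\colon\mathcal C\to\operatorname{coh}\mathbb X$ and maps*
$$\theta\colon\operatorname{Hom}_{\mathcal C}(\pi F,Y)\to\operatorname{Hom}(F,\mathcal HY),$$
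*natural in split bundles $F$ and in $Y\in\mathcal C$, with the following properties. Write $\mathcal H^nY=\mathcal H(Y[n])$.*

(a) *For each $Y$, the map $\theta$ is bijective when $F=\mathcal O(-x)$ with $x\gg0$.*

(b) *We have $\mathcal H^{n+714}\cong\mathcal H^n$, compatibly with $\theta$.*

(c) *For a coherent sheaf $F$, we have $\mathcal H^n(\pi F)=0$ unless $714\mid n$.*

*Proof.* Let $\mathcal HY$ be the quasi-coherent sheaf associated with the graded $S$-module
$$h(Y)=\bigoplus_{x\in\mathbb L}\operatorname{Hom}_{\mathcal C}(\pi\mathcal O(-x),Y).$$
Let $\theta$ be the canonical map from homogeneous elements to sections. Sheafification is exact, so $\mathcal H$ is cohomological. Part (b) follows from $\pi\circ[714]\cong\pi$, and (c) from (3.2) and Serre vanishing.

We prove coherence and (a). Every complex $\operatorname{RHom}(T,\mathcal O(-x))$ has cohomology in degrees $[0,16]$. Under Happel's equivalence, $\mathcal O(-x)$ is therefore an iterated extension of modules $\Omega^iV^i$, where $0\le i\le16$ and $V^i$ lies in degree zero. So it is represented by a graded module concentrated in degrees $[0,16]$, whose injective hull lies in degrees $[-1,16]$. These bounds do not depend on $x$.

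Let $\widetilde Y$ be the $\mathbb Z$-graded module with $\widetilde Y_n=Y_{n\bmod42}$, and put $Y'=\widetilde Y_{\ge-1}/\widetilde Y_{\ge18}$. For a graded module $W$ concentrated in degrees $[-1,16]$, there are natural identifications
$$\operatorname{Hom}_{\Lambda_k}(W,Y)=\operatorname{Hom}^{\mathbb Z}(W,\widetilde Y)=\operatorname{Hom}^{\mathbb Z}(W,Y').$$
Stable Hom is the cokernel of restriction from the injective hull of the source. Viewing the finite-dimensional module $Y'$ as an object of $\mathcal D$, we obtain
$$h(Y)\cong\bigoplus_x\operatorname{Hom}_{\mathcal D}(\mathcal O(-x),Y')$$
as graded $S$-modules.

Let $G$ be the zeroth cohomology sheaf of $Y'$. By Serre vanishing, the maps $Y'\leftarrow\tau_{\le0}Y'\to G$ identify $h(Y)$ with $\bigoplus_xH^0(\mathbb X,G(x))$ in degrees $x\gg0$. Hence $\mathcal HY\cong G$ is coherent, and (a) holds. ∎

## 4. Rigid complexes with prescribed cohomology

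**In Sections 4 and 5, $k$ is $\mathbb Q$ or $\mathbb F_p$.**

We first place an arbitrary $A$-module in a rigid diagram. We then turn the diagram into one rigid complex of sheaves. The first step uses the incidence constructions of Möbius and von Staudt, which also underlie Murphy's law for moduli spaces [Va].

Let $V$ be a vector space and $\Sigma\subseteq V\setminus0$ a finite set. A *linear relation* in $\Sigma$ is a triple $(u,v,w)$ of distinct elements such that $u,v$ are independent and $w=au+bv$ for some $a,b\in k$. Call $\Sigma$ a *net* if every map $\Delta\colon\Sigma\to V$ satisfying
$$\Delta(w)-a\Delta(u)-b\Delta(v)\in\langle u,v\rangle\quad\text{for all linear relations}\tag{4.1}$$
has the form $\Delta(v)=\varphi(v)+c_vv$, with $\varphi$ linear and $c_v\in k$.

**Lemma 4.1.** *If $3\le\dim V<\infty$, then every finite subset of $V\setminus0$ is contained in a net.*

*Proof.* Choose a basis $e_1,\dots,e_n$. The *frame* consists of the $e_i$ and the vectors $e_1+e_j$ for $j\ge2$. Define *constructible* vectors recursively. The frame is constructible. If two distinct planes are each spanned by constructible vectors, then every nonzero vector in their intersection is constructible.

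Let $\Sigma$ be obtained from the frame by finitely many such steps, and let $\Delta$ satisfy (4.1). After subtracting a linear map, $\Delta(e_i)=0$ for all $i$. Then $\Delta(e_1+e_j)\in\langle e_1,e_j\rangle$. After further subtracting a diagonal map, $\Delta(v)\in kv$ on the whole frame. By induction and (4.1), each later vector $w$ has $\Delta(w)$ in both planes defining $w$, so $\Delta(w)\in kw$. Thus $\Sigma$ is a net.

It remains to show that every nonzero vector is constructible. Call a vector *affine* if its first coordinate is 1. Let $j,l\ge2$ be distinct. Intersecting $\langle w,e_j\rangle$ with $\langle w,e_l\rangle$ gives:

$(\dagger)$ An affine vector $w$ is constructible if $w-w_je_j$ and $w-w_le_l$ are.

In particular $e_1+e_j+e_l$ is constructible. Intersecting $\langle e_j,e_l\rangle$ with $\langle e_1,e_1+e_j+e_l\rangle$ and with $\langle e_1+e_j,e_1+e_l\rangle$ constructs $e_j\pm e_l$. If $e_1+ae_j$ is constructible, then so is $w=e_1+ae_j+e_l$, and hence so are
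$$e_1+(a\pm1)e_j\in\langle w,\pm e_j-e_l\rangle\cap\langle e_1,e_j\rangle.$$
Together with $(\dagger)$, this constructs all affine vectors with integer coordinates.

Since $k$ is a prime field, every line is spanned by a vector $w$ with integer coordinates. Let $u$ be an integral affine vector outside $kw$. The plane $\langle w,u\rangle$ is spanned by the integral affine vectors $u$ and $w-(w_1-1)u$. Integral affine vectors span $V$ and $n\ge3$, so there are two distinct planes of this form. They meet in $kw$. ∎

View $A$-modules as representations of the quiver $Q$ of $A$. Let $P_i$ be the projective module with $\operatorname{Hom}(P_i,V)=V_i$. We use two properties of $A$.

**(A1)** The quiver $Q$ has no oriented cycles, and each arrow is the only path from its source to its target.

**(A2)** Let $\varepsilon^2=0$ and $\lambda_\alpha\in k$. If the elements $(1+\varepsilon\lambda_\alpha)\alpha$ of $A[\varepsilon]$ satisfy the defining relations of $A$, then there are $\mu_i\in k$ with $\lambda_\alpha=\mu_j-\mu_i$ for every arrow $\alpha\colon i\to j$.

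The first is clear. For the second, the hypothesis says that the sums of $\lambda$ agree along the two sides of each commutative square, and along the three arms of each copy of the quiver of $C$. Attach two discs to the quiver of $C$, between consecutive arms, to get a contractible cell complex $Z$. Then $\lambda$ is a cellular 1-cocycle on $Z^{16}$, hence a coboundary.

**Proposition 4.2.** *Let $V\in\operatorname{mod}A$ have $A^3$ as a summand. There are a finite subposet $\mathsf P\subset\mathbb N^4$ with a greatest element $\infty$, and a functor $L\colon\mathsf P\to\operatorname{mod}A$, such that:*

- *$L(\infty)=V$, and $L(p)$ is projective for $p\ne\infty$;*
- *$\operatorname{Ext}^1(L,L)=0$ in the category of functors $\mathsf P\to\operatorname{mod}A$.*

*Proof.* **Choice of vectors.** Each $V_i$ has dimension at least three, and each arrow acts with rank at least three. For an arrow $\alpha\colon i\to j$, choose vectors $v_a\in V_i$ mapping to a basis of $\alpha V_i$, and a basis $(n_b)$ of $\ker\alpha$. Let $W_\alpha$ consist of the vectors
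$$v_a,\qquad v_1+v_a\ \ (a\ge2),\qquad v_1+n_b,\qquad v_2+n_b.$$
None of them lies in $\ker\alpha$. Moreover, for a linear map $\delta\colon V_i\to V_j$,
$$\delta(v)\in k\,\alpha v\ \text{ for all }v\in W_\alpha\quad\Longrightarrow\quad\delta\in k\alpha.\tag{4.2}$$
Indeed, the scalars belonging to the $v_a$ must agree, and $\delta(n_b)\in k\,\alpha v_1\cap k\,\alpha v_2=0$.

By Lemma 4.1, choose nets $\Sigma_i\subset V_i$ with $W_\alpha\subseteq\Sigma_i$ and $\alpha W_\alpha\subseteq\Sigma_j$ for every arrow $\alpha\colon i\to j$. Let $\Sigma$ be their disjoint union. Let $\mathcal R$ consist of all linear relations in the $\Sigma_i$, together with the *arrow relations* $(v,w)$, where $v\in W_\alpha$ and $w=\alpha v$.

**The poset.** Number the elements of $\Sigma\sqcup\mathcal R$ by distinct integers $n(\cdot)$ with $0<n(\cdot)<B$. The poset $\mathsf P$ consists of the following points of $\mathbb N^4$.

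| Element | Coordinates |
|---|---|
| $v\in\Sigma$ | $(n(v),\,B-n(v),\,B,\,B)$ |
| $r\in\mathcal R$ | $(B,\,B,\,n(r),\,B-n(r))$ |
| $[v,r]$, where $v$ occurs in $r$ | $(n(v),\,B-n(v),\,n(r),\,B-n(r))$ |
| $\infty$ | $(B,\,B,\,B,\,B)$ |

Apart from $p<\infty$, the only strict inequalities are $[v,r]<v$ and $[v,r]<r$.

**The diagram.** For $v\in\Sigma_i$, put $L[v,r]=L(v)=P_i$. The map between them is the identity, and $L(v)\to V$ is given by $v$.

For a linear relation $r$ given by $w=au+bv$ in $\Sigma_i$, put $L(r)=P_i^2$, mapping to $V$ by $(u,v)$. The maps from $L[u,r]$, $L[v,r]$ and $L[w,r]$ are $(1,0)$, $(0,1)$ and $(a,b)$.

For an arrow relation $r$ given by $w=\alpha v$ with $\alpha\colon i\to j$, put $L(r)=P_i$, mapping to $V$ by $v$. The maps from $L[v,r]$ and $L[w,r]$ are the identity and $\alpha\colon P_j\to P_i$.

By (A1), in these two cases the map $L(r)\to V$ restricts to isomorphisms
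$$L(r)_i\xrightarrow{\ \sim\ }\langle u,v\rangle\qquad\text{and}\qquad L(r)_j\xrightarrow{\ \sim\ }kw.\tag{4.3}$$

**Rigidity.** Consider an extension $0\to L\to L'\to L\to0$. Regard $L'$ as a diagram of $A[\varepsilon]$-modules whose subobject is $\varepsilon L$, and put $V'=L'(\infty)$. For $v\in\Sigma_i$, choose a lift $g_v\in L'(v)_i$ of the generator of $P_i$. Let $\tilde v\in V'_i$ be its image.

The maps $L'[v,r]\to L'(v)$ are isomorphisms. So $g_v$ also determines an element of $L'(r)$ whenever $v$ occurs in $r$. Define the *defect* of a relation $r$ to be
$$g_w-ag_u-bg_v\in\varepsilon L(r)_i\qquad\text{or}\qquad g_w-\alpha g_v\in\varepsilon L(r)_j,$$
according to its type. Mapping the defects to $V'$ gives
$$\tilde w-a\tilde u-b\tilde v\in\varepsilon\langle u,v\rangle,\qquad\tilde w-\alpha\tilde v\in\varepsilon kw.\tag{4.4}$$

Choose linear sections $s_i\colon V_i\to V_i'$, and write $\tilde v=s_i(v)+\varepsilon\Delta(v)$. By (4.4), $\Delta$ satisfies (4.1) on each net $\Sigma_i$. We may change $s_i$ by $\varepsilon$ times a linear map, and multiply each $g_v$ by an element of $1+\varepsilon k$. We can therefore arrange that
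$$\tilde v=s_i(v)\quad\text{for all }v\in\Sigma_i.\tag{4.5}$$

For $\alpha\colon i\to j$, write $\alpha s_i-s_j\alpha=\varepsilon\delta_\alpha$. By (4.4) and (4.2), we have $\delta_\alpha=\lambda_\alpha\alpha$ for a scalar $\lambda_\alpha$. Thus $\alpha$ acts on $V'\cong V[\varepsilon]$ as $(1+\varepsilon\lambda_\alpha)\alpha$. Since $V$ is faithful, (A2) gives $\lambda_\alpha=\mu_j-\mu_i$. Multiply $s_i$, and all $g_v$ with $v\in\Sigma_i$, by $1+\varepsilon\mu_i$. Then $s=(s_i)$ is $A$-linear and (4.5) still holds.

Now every defect maps to zero in $V'$, so every defect is zero by (4.3). The $g_v$ therefore define compatible sections at all $v$, $[v,r]$ and $r$. By (4.5) they are compatible with $s$. Hence the extension splits. ∎

**Proposition 4.3.** *Let $G\in\operatorname{coh}\mathbb X$. There is a complex of split bundles*
$$R=(R_2\xrightarrow{d_2}R_1\xrightarrow{d_1}R_0),$$
*in degrees $-2,-1,0$, such that $\operatorname{Hom}_{\mathcal D}(R,R[1])=0$ and $G$ is a summand of $\operatorname{coker}d_1$. The line bundles $\mathcal O(-x)$ occurring in $R$ can be chosen with $x$ beyond any prescribed bound.*

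*Proof.* Choose a twist $U$ of $T$ such that $G$ is $U$-regular. Apply Proposition 4.2 to $\operatorname{Hom}(U,G\oplus U^3)$. The resulting diagram comes from a diagram $L\colon\mathsf P\to\operatorname{coh}\mathbb X$ of $U$-regular sheaves with $L(\infty)=G\oplus U^3$. Any self-extension of $L$ again consists of $U$-regular sheaves. Since $\operatorname{Hom}(U,-)$ is exact and fully faithful on these, $\operatorname{Ext}^1(L,L)=0$.

**Encoding the order by twists.** Divide the sixteen factors of $\mathbb X$ into four blocks of four, and fix a large integer $h$. For $p=(p_1,\dots,p_4)\in\mathsf P$, let $U_p$ be the twist of $T$ by $-2(h+p_s)\vec c$ in every factor of the $s$-th block.

On $X$, the complex $\operatorname{RHom}(T_X,T_X(2n\vec c))$ is concentrated in degree 0 if $n\ge0$, and in degree 1 if $n<0$. For $n=0$ this is the tilting property. For $n\ne0$ it follows by comparing degrees and using Serre duality. By the Künneth formula,
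$$\operatorname{RHom}(U_p,U_q)\text{ is concentrated in degree }4\cdot\#\{s\mid p_s<q_s\}.\tag{4.6}$$

Let $E_p$ be the diagram with value $U_p$ at every $q\ge p$, with identity maps between these values, and zero elsewhere. Then $\operatorname{Hom}(E_p,K)=\operatorname{Hom}(U_p,K(p))$ for every diagram $K$. Put $\mathcal F=\operatorname{add}\bigoplus_pE_p$. By (4.6), $\operatorname{Hom}(U_p,U_q)=0$ unless $q\le p$. Hence *evaluation at $\infty$ is fully faithful on $\mathcal F$.*

**A resolution.** Call a diagram $K$ *regular* if each $K(p)$ is $U_p$-regular. Objects of $\mathcal F$ are regular by (4.6), and $L$ is regular for $h$ large.

Let $F\to K$ be a right $\mathcal F$-approximation of a regular diagram. Each map $\operatorname{Hom}(U_p,F(p))\to\operatorname{Hom}(U_p,K(p))$ is onto. Since $U_p$ generates $K(p)$, the map $F\to K$ is onto. The long exact sequence shows that its kernel is regular. Iterating, we obtain an exact sequence
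$$F_2\xrightarrow{d_2}F_1\xrightarrow{d_1}F_0\xrightarrow{d_0}L\to0$$
in which each $F_i\to\operatorname{im}d_i$ is a right $\mathcal F$-approximation. Put $R_i=F_i(\infty)$. The cokernel of $R_1\to R_0$ is $G\oplus U^3$, and taking $h$ large gives the prescribed bound.

**Rigidity.** By (4.6), $\operatorname{Ext}^t(R_i,R_j)=0$ for $1\le t\le3$. Since $R$ has only three terms, the hyper-Ext spectral sequence shows that every map $R\to R[1]$ in $\mathcal D$ is represented by a chain map. By full faithfulness, such a chain map comes from maps $f_1\colon F_1\to F_0$ and $f_2\colon F_2\to F_1$ with $f_1d_2=d_1f_2$. We suppress signs.

The map $d_0f_1$ vanishes on $\operatorname{im}d_2$, so it factors through $\operatorname{im}d_1=\ker d_0$. Since $\operatorname{Ext}^1(L,L)=0$, the induced map $\ker d_0\to L$ extends to $F_0$. Lift the extension to $h_0\colon F_0\to F_0$. Then $f_1-h_0d_1$ lands in $\ker d_0$, so it equals $d_1h_1$ for some $h_1$. Likewise $f_2-h_1d_2$ lands in $\ker d_1$, so it equals $d_2h_2$ for some $h_2$. Thus the chain map is null-homotopic. ∎

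## 5. Detecting self-extensions

Call $Y\in\mathcal C$ *sparse* if $\mathcal H^nY=0$ whenever $14\nmid n$.

**Lemma 5.1.** *If $\mathcal C$ contains an invariant, non-rigid, undetected object, then it contains a sparse one.*

*Proof.* Let $Y$ be such an object, and fix $i\in\mathbb Z$. Choose a twist $U$ of $T$ so negative that, for all $n$ and $j$, the sheaf $\mathcal H^nY$ is $U(j\omega)$-regular and
$$\theta\colon\operatorname{Hom}(\pi U(j\omega),Y[n])\to\operatorname{Hom}(U(j\omega),\mathcal H^nY)$$
is bijective. These are finitely many conditions, by Lemma 3.2(b) and $3\omega=0$. By Lemma 3.1, the object
$$N=\bigoplus_{j=0}^{50}\sigma^j\pi U[-i]=\bigoplus_{j=0}^{50}\pi U(j\omega)[14j-i]$$
is invariant and rigid. Form the triangle (2.2). By Lemmas 2.1 and 2.2, $Y_N$ is again invariant, non-rigid and undetected.

All congruences below are modulo 14. By Lemma 3.2(c), $\mathcal H^nN_0=0$ unless $n\equiv i$. If $n\equiv i$, then some $\pi U(j\omega)[-n]$ is a summand of $N$. Every map $U(j\omega)\to\mathcal H^nY$ then factors through $\mathcal H^nN_0$, so $\mathcal H^nN_0\to\mathcal H^nY$ is onto. The long exact sequence gives
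$$\mathcal H^nY_N=0\quad(n\equiv i),\qquad\mathcal H^nY_N\cong\mathcal H^nY\quad(n\not\equiv i,\,i-1).$$
Apply this construction successively for $i=13,12,\dots,1$. The result is sparse. ∎

The next proof uses Adams resolutions and the ghost lemma; compare [Ch].

**Lemma 5.2.** *Let $Y$ be invariant, non-rigid and sparse. There are a triangle $Y\to E\to Y\xrightarrow{\xi}Y[1]$ and an integer $n\in14\mathbb Z$ for which the exact sequence*
$$0\to\mathcal H^nY\to\mathcal H^nE\to\mathcal H^nY\to0\tag{5.1}$$
*does not split.*

*Proof.* For every such triangle and every $n$, the sequence (5.1) is exact because $Y$ is sparse. By Serre duality, there are $\xi,\zeta\colon Y\to Y[1]$ with $\zeta[1]\xi\ne0$. Let $E_\xi,E_\zeta$ be the middle terms of their triangles. Suppose that (5.1) splits for both triangles and all $n$. We show that $\zeta[1]\xi=0$, a contradiction.

Choose a sufficiently negative twist $U$ of $T$, and put
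$$\Pi=\bigoplus_{n=0}^{713}\pi U[-n],\qquad H=\operatorname{Hom}(\Pi,-).$$
By (3.2), $\operatorname{End}\Pi$ is a product of 714 copies of $A$. The category $\operatorname{add}\Pi$ is closed under shifts and generates $\mathcal C$, so $HZ=0$ implies $Z=0$.

For $Z=Y,E_\xi,E_\zeta$, Lemma 3.2 identifies the $n$-th component of $HZ$ with the $A$-module $\operatorname{Hom}(U,\mathcal H^nZ)$. Thus $H$ takes both triangles to split short exact sequences. Also, $HY$ has nonzero components only for $14\mid n$, and it has projective dimension at most 16 by (3.1).

Starting with $Y_0=Y$, form triangles
$$Y_{s+1}\to\Pi_s\to Y_s\xrightarrow{g_s}Y_{s+1}[1]$$
in which $\Pi_s\in\operatorname{add}\Pi$ and $H\Pi_s\to HY_s$ is a projective cover. Then $HY_s$ is the $s$-th syzygy of $HY$, so it too has nonzero components only for $14\mid n$. Moreover $Y_{17}=0$. Hence $Y_{15}$ is the cone of a map $\Pi_{16}\to\Pi_{15}$.

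Call a map $f$ a *ghost* if $Hf=0$. Each $g_s$ is a ghost, and every ghost with source $Y_s$ factors through $g_s$.

Compose $H\Pi_0\to HY$ with a section of $HE_\xi\to HY$. The result is induced by a map $\ell\colon\Pi_0\to E_\xi$ lifting $\Pi_0\to Y$. Complete it to a morphism of triangles
$$\begin{array}{ccccccc}
Y_1&\to&\Pi_0&\to&Y&\xrightarrow{g_0}&Y_1[1]\\
\downarrow{\scriptstyle\eta}&&\downarrow{\scriptstyle\ell}&&\|&&\downarrow\\
Y&\to&E_\xi&\to&Y&\xrightarrow{\ \xi\ }&Y[1].
\end{array}$$
The map $H\ell$ vanishes on $HY_1$, and $HY\to HE_\xi$ is injective. So $\eta$ is a ghost, and $\xi=\eta[1]g_0$ is a composite of two ghosts. The same holds for $\zeta$.

Being a ghost, $\eta$ factors through $Y_2[1]$. For $1\le s\le13$, every map $Y_{s+1}[s]\to Y$ is a ghost, because the two objects have no nonzero component of $H$ in common. Such a map therefore factors through $Y_{s+2}[s+1]$. It follows that $\xi$ factors through a map $f\colon Y_{15}[15]\to Y[1]$.

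Write $\zeta[1]=\gamma_2\gamma_1$ with $\gamma_1,\gamma_2$ ghosts. Then $\gamma_1f$ vanishes on $\Pi_{15}[15]$, so it factors through $\Pi_{16}[16]$. Hence $\gamma_2\gamma_1f=0$, and $\zeta[1]\xi=0$. ∎

**Proposition 5.3.** *Every invariant non-rigid object of $\mathcal C$ is detected.*

*Proof.* Suppose not. By Lemma 5.1 there is a sparse counterexample $Y$. Choose $Y\to E\to Y\xrightarrow{\xi}Y[1]$ as in Lemma 5.2. After shifting by a multiple of 14, we may assume that $\mathcal HE\to\mathcal HY$ has no section.

Apply Proposition 4.3 to $G=\mathcal HY$. Choose $R$ so negative that $\theta$ is bijective for maps from each $\pi R_i$ to $Y$ and to $Y[-1]$. Let $r_0\colon\pi R_0\to Y$ correspond under $\theta$ to the composite of the projections
$$R_0\to\operatorname{coker}d_1\to G.$$
Then $r_0\circ\pi d_1=0$, so $r_0$ extends to $\pi(R_1\to R_0)$. The obstruction to extending it further to $\pi R$ lies in
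$$\operatorname{Hom}(\pi R_2[1],Y)\cong\operatorname{Hom}(R_2,\mathcal H^{-1}Y)=0.$$
So $r_0$ extends to a map $r\colon\pi R\to Y$.

By Lemma 3.1, $\pi R$ is a summand of an invariant rigid object. Since $Y$ is undetected, $\xi r=0$, and $r$ lifts to $E$. Restricting the lift gives $r_0'\colon\pi R_0\to E$, which lifts $r_0$ and satisfies $r_0'\circ\pi d_1=0$. Hence $\theta(r_0')$ induces a map $\operatorname{coker}d_1\to\mathcal HE$ lifting the projection onto $G$. Its restriction to the summand $G$ is a section of $\mathcal HE\to\mathcal HY$. This is a contradiction. ∎

## 6. Proof of the theorem

We use the standard fact that, if $\mathcal M\subseteq\operatorname{mod}\Lambda$ is 2-cluster tilting, then every module $Y$ has a resolution
$$0\to M_1\to M_0\to Y\to0,\qquad M_0,M_1\in\mathcal M.\tag{6.1}$$
Indeed, the kernel $M_1$ of a right $\mathcal M$-approximation satisfies $\operatorname{Ext}^1(\mathcal M,M_1)=0$.

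### Part (1)

Put $c=(\vec c,\dots,\vec c)\in\mathbb L$ and $X_n=\pi\mathcal O(nc)$ for $n\in\mathbb Z$. By the Künneth formula, $\mathcal O(nc)$ has cohomology only in degrees 0 and 16. By (3.2),
$$\operatorname{Hom}_{\mathcal C}(X_n,X_{n'}[1])=0,\qquad\operatorname{Hom}_{\mathcal C}(X_n,X_{n'})=S_{(n'-n)c}.$$
The second space is $k$ for $n'=n$ and zero for $n'<n$. So the $X_n$ are represented by pairwise non-isomorphic indecomposable modules with no extensions between them.

Suppose that $\operatorname{add}M$ is 2-cluster tilting, and put $\Gamma=\operatorname{End}M$. We follow the tilting argument of [I1]. Let $Y$ be a module with $\operatorname{Ext}^1(Y,Y)=0$. Applying $\operatorname{Hom}(M,-)$ to (6.1) shows that the $\Gamma$-module $W=\operatorname{Hom}(M,Y)$ has projective dimension at most one, and that
$$\operatorname{Ext}^1_\Gamma(W,W)=\operatorname{coker}\bigl(\operatorname{Hom}(M_0,Y)\to\operatorname{Hom}(M_1,Y)\bigr)\subseteq\operatorname{Ext}^1(Y,Y)=0.$$
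Thus $W$ is a partial tilting module. By Bongartz [Bo], the number of its non-isomorphic indecomposable summands is at most the number of simple $\Gamma$-modules. The functor $\operatorname{Hom}(M,-)$ is fully faithful, since $M$ is a generator, so the same bound holds for $Y$. Taking $Y=X_1\oplus\dots\oplus X_n$ with $n$ large gives a contradiction.

### Part (2)

First let $k$ be a prime field. Since $k$ is countable, $\mathcal C$ has countably many isomorphism classes. By (3.3) and Propositions 5.3 and 2.4, some subcategory of $\mathcal C$ satisfies $(*)$. It is 2-cluster tilting by Lemma 2.3. Its preimage $\mathcal M\subseteq\operatorname{mod}\Lambda_k$ is then 2-cluster tilting. Indeed, $\operatorname{Ext}^1$ is computed in $\mathcal C$, and stable approximations become module approximations after adding projective covers or injective hulls.

Now let $K$ be an algebraic extension of the prime field $k$, and put
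$$\mathcal M_K=\operatorname{add}\{M\otimes_kK\mid M\in\mathcal M\}.$$
This subcategory is rigid and contains the projective $\Lambda_K$-modules. Every $\Lambda_K$-module has the form $Y'\otimes_{K'}K$, for a finite subextension $K'/k$ and a $\Lambda_{K'}$-module $Y'$. Since $K'/k$ is separable, this is a summand of $Y'\otimes_kK$. So the image of $\mathcal M_K$ in $\underline{\operatorname{mod}}\,\Lambda_K$ satisfies $(*)$, and $\mathcal M_K$ is 2-cluster tilting.

### Part (3)

The obstruction is analogous to Mumford's use of 2-forms in the study of zero-cycles [Mu]. Choose $t_1,t_2\in k$ and derivations $\partial_1,\partial_2$ of $k$ such that $\partial_it_j$ is 1 for $i=j$ and 0 otherwise.

For a $\Lambda_k$-module $Y$, let $\Lambda_{\mathbb Q}$ act diagonally on $Y\oplus Y$, and let $\lambda\in k$ act by
$$\lambda\cdot(y,y')=(\lambda y,\ \lambda y'-\partial_i(\lambda)y).$$
This defines a class $\delta_i(Y)\in\operatorname{Ext}^1(Y,Y)$. In a basis of $Y$, it is the first-order deformation obtained by applying $\partial_i$ to the matrices of the action of $\Lambda_{\mathbb Q}$. The construction is natural: $\delta_i(Y')f=f\delta_i(Y)$ for every $f\colon Y\to Y'$.

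Suppose that a 2-cluster tilting subcategory exists. Let $\eta\in\operatorname{Ext}^1(Y,M_1)$ be the class of (6.1). Since $\delta_1(M_0)=0$, naturality shows that $\delta_1(Y)$ vanishes on $M_0$. So $\delta_1(Y)=f\eta$ for some $f\colon M_1\to Y$. Therefore, for every module $Y$,
$$\delta_2(Y)\,\delta_1(Y)=f\,\delta_2(M_1)\,\eta=0\quad\text{in }\operatorname{Ext}^2(Y,Y).\tag{6.2}$$

Let $V_t$ be the $C$-module with $k$ at every vertex, on which the first arrows of the three arms act by $1$, $t$ and $-1-t$, and all other arrows act by 1. The self-extension of $V_{t_i}$ defined by $\partial_i$ does not split, because it changes the ratio of the first two arms. Regard
$$Y=V_{t_1}\otimes V_{t_2}\otimes C^{\otimes14}$$
as a $\Lambda_k$-module concentrated in degree zero. The class $\delta_i(Y)$ is this self-extension in the $i$-th factor, tensored with the other factors. Taking degree-zero components is exact and sends $\delta_2(Y)\delta_1(Y)$ to the corresponding product in $\operatorname{Ext}^2_A(Y,Y)$. That product is nonzero by the Künneth formula, contradicting (6.2). ∎
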